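\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\numberwithin{equation}{section}
\newenvironment{proof}{{\it Proof.}}{\hfill $\square$ \vskip 4mm}
\def\ot{\otimes}
\def\one{\mathbf 1}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cT{\mathcal T}\def\cY{\mathcal Y}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\len}{len}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vect}{Vec}\DeclareMathOperator{\ch}{ch}
\begin{document}
\title{Semisimple braided categories, quantum groups\\ and Deligne's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
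\maketitle

\begin{abstract}
We prove a braided version of Deligne's theorem for semisimple categories. Every finitely generated semisimple braided tensor category of moderate growth over $\mathbb C$ has a braided tensor functor to a product of three kinds of categories: representations of quantum groups at parameters which are not roots of unity, vector spaces graded by a lattice, and a braided fusion category. The functor is fully faithful if the symmetric center is trivial. Nothing is assumed about the fusion rules, the eigenvalues of the braiding, unitarity or pivotality. As a consequence, such a category is {\em pseudosymmetric} if and only if it has a braided tensor functor to a pointed category.
\end{abstract}

\section*{Introduction}

A tensor category has {\em moderate growth} if the lengths of the tensor powers of each object grow at most exponentially. Deligne proved in \cite{deligne} that a symmetric tensor category of moderate growth over $\mathbb C$ has a symmetric tensor functor to super vector spaces, and therefore consists of representations of a supergroup. When the symmetry is replaced by a braiding, three further sources of semisimple examples appear: quantum groups, bicharacters of lattices, and braided fusion categories. One would like to know whether there are any others.

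This question has been approached in two ways. The first is to weaken the symmetry condition only a little. Drinfeld treated formal deformations of symmetric categories \cite{drinfeld}, and Etingof and Gelaki classified {\em quasisymmetric} categories, while pointing out that Drinfeld's method does not reach general braided categories \cite{eg}. Panaite, Staic and Van Oystaeyen introduced {\em pseudosymmetric} braidings and determined the Yetter--Drinfeld categories which are pseudosymmetric \cite{psvo}. By \cite{ps}, these are the braidings for which pure braid groups act through their abelianizations. The second way is to prescribe the fusion rules, as was done by Kazhdan and Wenzl in type $A$ \cite{kw}, by Tuba and Wenzl in types $B,C,D$ \cite{tw}, and by Martirosyan and Wenzl in type $G_2$ \cite{mw}. When the fusion rules are unknown, the main general result is due to Etingof and Penneys \cite{ep}: every rigid braided category of moderate growth has a semisimplification. This makes a description of the semisimple ones all the more desirable.

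Our main result (Theorem \ref{main}) is that the three sources above account for everything. If $\cC$ is a finitely generated semisimple braided tensor category of moderate growth, then there is a braided tensor functor
\[
\cC\longrightarrow \Rep U_{q_1}(\mathfrak g_1)\boxtimes\dots\boxtimes\Rep U_{q_m}(\mathfrak g_m)\boxtimes\Vect_\Lambda^\beta\boxtimes\,\cE ,
\]
where the $\mathfrak g_i$ are simple Lie algebras, the $q_i$ are not roots of unity, $\beta$ is a bicharacter of a lattice $\Lambda$, and $\cE$ is a braided fusion category. The functor can fail to be full only because of the symmetric center of $\cC$, to which Deligne's theorem applies. The factor $\cE$ is unavoidable, and we say nothing about its classification, nor about categories which are not semisimple.

The proof builds a highest weight theory without knowing a group in advance. In Section 2 we show by an entropy argument that the simple summands of $X^{\ot n}$ are subexponential in number and in dimension; this is growth in the sense of Banica and Vergnioux \cite{bv}. In Section 3 we construct an integer valued function which behaves like the height of a highest weight. We use Ocneanu's tube category \cite{ocneanu} over a non-archimedean field, together with Vafa's determinant relation \cite{vafa,etingof}. In Section 4 we deduce the existence of a tensor functor which plays the role of restriction to a maximal torus, and which makes the braiding triangular. The guiding example is the description of intertwiners by their leading coefficients, as in \cite{ev}. In Section 5 we read off Chevalley generators from the triangular braiding, using a factorization of Heckenberger and Schneider \cite{hs} and the principle, familiar from Rosso's work \cite{rosso}, that finiteness forces a Cartan matrix. The last section contains some consequences, among them a characterization of pseudosymmetric categories.

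\section{Preliminaries}

We work over $\mathbb C$ and follow the terminology of \cite{egno}. The unit object is $\one$, identity morphisms are written $1$, and $c^2_{Y,Z}=c_{Z,Y}c_{Y,Z}$ is the double braiding. An object is {\bf transparent} if its double braiding with every object is trivial; these objects form the {\bf symmetric center}. We write $\len Y$ for the length of $Y$, $[Y:a]$ for the multiplicity of a simple object $a$, and $\Gr(\cC)$ for the Grothendieck ring.

\begin{definition}
A semisimple braided tensor category $\cC$ is {\bf admissible} if it has an object $X$ such that every simple object occurs in some $X^{\ot n}$ and $\len X^{\ot n}$ grows at most exponentially.
\end{definition}

We always choose such a generator with $X\cong X^*$ and $\one\subset X$. For a simple object $a$, let $|a|$ be the least $n$ with $a\subset X^{\ot n}$; for any $Y$, let $|Y|$ be the maximum over its simple summands. We call $\cC$ {\bf finite} if it has finitely many simple objects. The {\bf adjoint subcategory} $\cC_{ad}$ is generated by the objects $a\ot a^*$, for $a\subset X$ simple. It is the trivial component of the universal grading of $\cC$, whose group is finitely generated abelian.

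The quotient of the Drinfeld isomorphisms of $c$ and of the reverse braiding \cite[\S8.9]{egno} is a natural automorphism $\kappa$ of the identity functor such that
\begin{equation}\label{kappa}
\kappa_{Y\ot Z}=(c^2_{Y,Z})^2(\kappa_Y\ot\kappa_Z).
\end{equation}
In particular, all double braidings of an admissible category are diagonalizable.

For a bicharacter $\beta$ of a lattice $\Lambda$, let $\Vect_\Lambda^\beta$ be the category of finite dimensional $\Lambda$-graded spaces with the flip multiplied by $\beta$. For $\mathfrak g$ simple and $q$ not a root of unity, $\Rep U_q(\mathfrak g)$ is the semisimple category of finite dimensional modules of type 1 \cite{jantzen}. After a choice of $\log q$ it is braided by the universal $R$-matrix, which we take to be $q^{(\lambda,\mu)}$ plus terms lowering the first factor and raising the second.

\begin{definition}
A {\bf standard category} is a product $\Rep U_{q_1}(\mathfrak g_1)\boxtimes\dots\boxtimes\Rep U_{q_m}(\mathfrak g_m)\boxtimes\Vect_\Lambda^\beta\boxtimes\,\cE$, with $m\ge0$ and $\cE$ a braided fusion category.
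\end{definition}

We will use the following construction twice. Let $\cD$ be admissible and graded by a lattice $\Lambda$, and divide its braiding by a bicharacter $\beta$. Suppose that some invertible objects $g_i$, of linearly independent degrees, become transparent with trivial self-braiding. Identifying them with $\one$ (de-equivariantization) gives a braided functor $\Pi$ to an admissible category $\overline\cD$, whose simple objects are the orbits of simple objects under the $g_i$. Then
\begin{equation}\label{split}
\cD\to\Vect_\Lambda^\beta\boxtimes\,\overline\cD,\qquad y\mapsto(\deg y)\boxtimes\Pi(y),
\end{equation}
is fully faithful, and it is braided for the original braiding of $\cD$.

\begin{lemma}\label{lattice}
Let $\cD$ be admissible with $\cD_{ad}$ finite, and let $\Lambda$ be its universal grading group modulo torsion. Then $\cD$ is a full $\Lambda$-graded braided subcategory of $\Vect_\Lambda^\beta\boxtimes\,\cE$, with $\beta$ symmetric and $\cE$ a braided fusion category.
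\end{lemma}
\begin{proof}
The graded components of $\cD$ are invertible bimodule categories over $\cD_{ad}$, and these form a finite group \cite{eno1}. So, for a basis $\lambda_i$ of $\Lambda$ and some $N$, there are invertible objects $g_i$ of degree $N\lambda_i$. The double braiding with $g_i$ is a character $\chi_i$ of the universal grading group. After taking powers, we may assume that it factors through $\Lambda$. Choose $\beta$ symmetric with $\beta(\lambda_i,\lambda_j)^{2N^2}=\chi_i(N\lambda_j)$. Once the braiding is divided by $\beta$, the $g_i^{2N}$ are transparent with trivial self-braiding. They have finitely many orbits, so (\ref{split}) applies.
\end{proof}

In the situation of this lemma, Vafa's theorem for $\cE$ \cite{etingof} gives:
\begin{equation}\label{eigen}
\begin{minipage}{0.85\textwidth}
the eigenvalues of the full twist on a product of objects of degrees $\mu_1,\dots,\mu_n$ are $\prod_{i<j}\beta(\mu_i,\mu_j)^2$ times roots of unity.
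\end{minipage}
\end{equation}

\begin{lemma}\label{cone}
Consider a commutative ring with a countable basis containing $\one$, and with nonnegative structure constants. Let $K\ne0$ be a closed convex cone of additive real functions, nonnegative on the basis. Assume that $K$ is stable under $\varphi\mapsto\varphi(a\,\cdot)$ and that $\varphi(a)\le C_a\varphi(\one)$ on $K$, for each basis element $a$. Then $K$ contains a ring homomorphism.
\end{lemma}
\begin{proof}
The set $\{\varphi\in K:\varphi(\one)=1\}$ is convex and compact. By the Schauder--Tychonoff theorem, the map $\varphi\mapsto\varphi((\one+a)\,\cdot)/\varphi(\one+a)$ has a fixed point, which is an eigenvector of $a$. The eigenvectors in $K$ with the same eigenvalue form a cone of the same kind. Repeat for all $a$ and use compactness.
\end{proof}

\section{The growth of simple objects}

From now on $\cC$ is admissible.

\begin{theorem}\label{growth}
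Let $\lambda=\lim[X^{\ot n}:\one]^{1/n}$. There is a unique ring homomorphism $d:\Gr(\cC)\to\mathbb R$, positive on simple objects, with $d(X)=\lambda$. It satisfies
\[
d(Y)=\lim(\len Y^{\ot n})^{1/n},\qquad v(n):=\sum_{|a|\le n}d(a)^2=e^{o(n)}.
\]
\end{theorem}
\begin{proof}
Let $K$ be the cone of nonnegative $\varphi$ with $\varphi(X\ot Y)\le\lambda\varphi(Y)$ for all $Y$. It contains any limit point, as $x\downarrow\lambda$, of the functions $Y\mapsto\sum_nx^{-n}[X^{\ot n}\ot Y:\one]$ normalized at $\one$. Lemma \ref{cone} gives $d$. It is positive since $d(a)d(a^*)\ge1$, and $d(X)\ge\lambda$ is clear.

We show that any such $d$ satisfies $d(a)\le e^{o(|a|)}$. Consider the symmetric graph on the simple objects with $[X\ot y:y']$ edges from $y$ to $y'$. Give each of them the probability $d(y')/\lambda d(y)$, which is at least $\lambda^{-2}$. The resulting Markov kernel $P$ is reversible for the measure $d^2$.

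Fix $N$ and put $I=\Hom(\one,X^{\ot N})$ and $\varepsilon=\log\lambda-\frac1N\log\dim I$. Let $\one=z_0,z_1,\dots,z_n=a$ be simple, with $z_{i+1}\subset z_i\ot X$. The space $H_i=\Hom(z_i,X^{\ot N}\ot z_i)$ contains $I$ and has a basis indexed by the closed paths $(y_0,\dots,y_N)$ at $z_i$. Tensoring on the right with $X$ and compressing to $z_{i+1}$ defines a map $H_i\to H_{i+1}$ which is the identity on $I$. Its matrix entry from $(y_j)$ to $(y_j')$ vanishes unless $y_j'\subset y_j\ot X\cong X\ot y_j$ for every $j$.

Choose a set $S_n$ of $\dim I$ paths whose coordinates are independent on $I\subset H_n$. The Cauchy--Binet formula gives successively such sets $S_{n-1},\dots,S_0$ for which the minors from $S_i$ to $S_{i+1}$ are nonzero. Hence there are bijections $S_i\to S_{i+1}$ moving each vertex of each path to an adjacent vertex.

Pick a path in $S_i$ and one of its $N$ edges, uniformly at random. The source and the target of this edge have the same distribution $p_i$, because the paths are closed. By the chain rule, the entropy of the edge given its source is at least $\frac1N\log|S_i|$. The mean of the logarithm of its probability is $-\log\lambda$. So its relative entropy with respect to $p_i(y)P(y,y')$ is at most $\varepsilon$. The same holds for the reversed edge. Writing $u=p_i/d^2$, we get from Pinsker's inequality
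\[
\sum_{y,y'}d(y)^2P(y,y')\,|u(y)-u(y')|\le\varepsilon':=2\sqrt{2\varepsilon}.
\]
Let $0<\eta<1$ and $u'=(1-\eta)u+\eta Pu$, so that $\sum u'd^2=1$. For adjacent $y,y'$ we always have $u'(y')\ge\eta\lambda^{-2}u(y)$. We have $u'(y')\ge(1-\eta)^2u(y)$ unless $y$ lies in a set of $p_i$-measure at most $\lambda^2\varepsilon'/\eta$.

Put $E_i=\sum p_i\log(d^2/p_i)$. Our bijection couples $p_i$ and $p_{i+1}$ along edges, so Gibbs' inequality gives
\[
E_{i+1}\le-\sum p_{i+1}\log u'\le E_i+\varepsilon'',\qquad
\varepsilon''=-2\log(1-\eta)+\frac{\lambda^2\varepsilon'}{\eta}\log\frac{\lambda^2}{\eta}.
\]
Also $E_0\le\log v(N)$ and $E_n\ge2\log d(a)-2N\log\lambda$. Thus $2\log d(a)\le n\varepsilon''+C_N$. Taking $\eta$ small and then $N$ large makes $\varepsilon''$ arbitrarily small, as required.

Since $d(a)\ge1/d(a^*)$, we have $d(a)=e^{o(|a|)}$. This gives the formula for $d(Y)$, and uniqueness. Finally, suppose that $X^{\ot k}$ has $m$ distinct simple summands, of dimension at most $D_k$. Every simple summand of $X^{\ot kj}$ occurs in one of at most $(j+1)^m$ products of $j$ of them, by commutativity. So $v(kj)\le(j+1)^mD_k^{2j}$, and $D_k^{1/k}\to1$.
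\end{proof}

In particular $d(a)=d(a^*)\ge1$. Also $\len(a\ot z)\le d(a)^2$ for simple $a,z$, since each summand has dimension at least $d(z)/d(a)$.

\begin{lemma}\label{summand}
Let $G$ be a linear monoidal functor from $\cC$ to a Krull--Schmidt monoidal category with $\End(\one)=\mathbb C$. Suppose that the latter has an additive and multiplicative function $r$, positive on nonzero objects, with $r(GX)\le d(X)$. If $GX=M\oplus M'$ with $M\ne0$, then $\one$ is a direct summand of $M'^{\ot j}\ot M\ot B$ for some $j$ and $B$.
\end{lemma}
\begin{proof}
Otherwise all summands $\one$ of $(GX)^{\ot n}$ come from $M'^{\ot n}$. Then $[X^{\ot n}:\one]\le r(M')^n$, whereas $r(M')<d(X)$.
\end{proof}

\section{The tube category and valuations}

\begin{definition}
A {\bf valuation} on $\cC$ is an integer valued function $w$ on the isomorphism classes of nonzero objects, with $w(Y\oplus Z)=\max(w(Y),w(Z))$ and $w(Y\ot Z)=w(Y)+w(Z)$.
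\end{definition}

Until Theorem \ref{valuation} we assume that $\cC$ is infinite and has a twist, that is, a square root of $\kappa$ satisfying the balancing axiom.

The {\bf tube category} $\cA$ has the same objects as $\cC$, and
\[
\cA(Y,Y')=\bigoplus_{a\text{ simple}}\Hom(Y\ot a,a\ot Y').
\]
Any $f:Y\ot A\to A\ot Y'$ defines an element $[f]_A$, the sum of its diagonal blocks for a decomposition of $A$. Composition is $[g]_B[f]_A=[(1\ot g)(f\ot1)]_{A\ot B}$. The {\bf degree} of an element is the largest $|a|$ at which it has a nonzero component. It is subadditive, and $\cC$ is the part of degree $0$.

The algebra $\cA(\one,\one)=\mathbb C\ot\Gr(\cC)$ is commutative. It is reduced, because the coefficient of $\one$ in $xx^*$ is positive for $x\ne0$. It acts centrally on $\cA$, the class of $A$ acting by $[c_{Y,A}]_A$. The category $\cC$ acts on $\cA$ by
\[
Z\triangleright Y=Z\ot Y,\qquad Z\triangleright[f]_A=[(c_{Z,A}\ot1)(1\ot f)]_A .
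\]
This action is $\cA(\one,\one)$-linear and does not increase degrees. The {\bf rotations} $\theta_Y=[1_{Y\ot Y}]_Y$ form a natural automorphism of the identity of $\cA$. Put $L_{Z,Y}=[1_Z\ot c_{Z,Y}^{-1}]_Z$; this element and its inverse have degree at most $|Z|$. The hexagon axioms and naturality give
\begin{equation}\label{lantern}
\theta_{Z\ot Y}=L_{Z,Y}\,(Z\triangleright\theta_Y),\qquad
L_{Z,Z'\ot Y}=(c_{Z,Z'}^{-1}\ot1)\,(Z'\triangleright L_{Z,Y})\,(c_{Z',Z}^{-1}\ot1).
\end{equation}

Let $\mathrm{gr}\Gr(\cC)$ be the graded ring associated with $|\cdot|$. As $\cC$ is infinite, some simple $t$ with $|t|=1$ is not nilpotent in this ring. We fix $t$. Let $\mathfrak n$ be the ideal of all $x\in\cA(Y,Y')$ such that $u'(t^*\triangleright x)u=0$ for all $u\in\cA(\one,t^*\ot Y)$ and $u'\in\cA(t^*\ot Y',\one)$.

\begin{lemma}\label{pi}
The algebra $\cA(Y,Y)/\mathfrak n$ embeds in a product of matrix algebras over fields, of size at most $d(t\ot Y)$.
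\end{lemma}
\begin{proof}
Let $\chi$ be a homomorphism from $\cA(\one,\one)$ to a field. We claim that the pairing $\chi(u'u)$ between $\cA(Z,\one)$ and $\cA(\one,Z)$ has rank at most $d(Z)$. Suppose that $(\chi(u_i'u_j))_{i,j\le k}$ is invertible, and that $\deg u_j\le D$. The $k^n$ elements
\[
(Z^{\ot(n-1)}\triangleright u_{j_n})\cdots(Z\triangleright u_{j_2})\,u_{j_1}\in\cA(\one,Z^{\ot n})
\]
pair with the analogous products of the $u_i'$ by the $n$-th tensor power of this matrix. They are therefore linearly independent, and of degree at most $nD$. So $k^n\le v(nD)\,d(Z)^n$, and the claim follows from Theorem \ref{growth}.

Now $\cA(Y,Y)$ acts on $\cA(\one,t^*\ot Y)$, specialized at $\chi$ and divided by the radical of the pairing. Since $\cA(\one,\one)$ is reduced, the common kernel of these actions is $\mathfrak n$.
\end{proof}

\begin{lemma}\label{primes}
For infinitely many $n$, the element $\theta_t^n$ is not congruent modulo $\mathfrak n$ to an element of degree less than $n$.
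\end{lemma}
\begin{proof}
Take $u=c_{t^*,t}^{-1}\,\mathrm{coev}$ and $u'=\mathrm{ev}$. Then
\[
u'(t^*\triangleright\theta_t^n)u=\sum_b\mathrm{tr}\bigl(\omega_n\,|\Hom(b,t^{\ot n})\bigr)\,b,\qquad\omega_n=c_{t,t^{\ot(n-1)}}^{-1}.
\]
If the lemma fails, these traces vanish for all $b$ with $|b|=n$, for all large $n$. Now $\omega_n^n$ is the inverse of the full twist, so it is a scalar on $\Hom(b,t^{\ot n})$. For $n=p$ prime, a vanishing trace thus forces $p$ to divide $[t^{\ot p}:b]$. Hence $t^p$ is divisible by $p$ in $\mathrm{gr}\Gr(\cC)$ for all primes $p>p_0$. The nonzero element $t^n$ is then divisible by $\prod_{p>p_0}p^{\lfloor n/p\rfloor}$. This grows faster than any exponential, because $\sum(\log p)/p$ diverges. But the coefficients of $t^n$ are at most $d(t)^n$.
\end{proof}

By a module over a linear category we mean a linear functor to vector spaces.

\begin{lemma}\label{module}
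There exist an algebraically closed field $\mathbb K\supset\mathbb C$, an absolute value on $\mathbb K$ trivial on $\mathbb C$, and a simple $\cA\ot\mathbb K$-module $m$, such that:\\
(i) $m(t)\ne0$, and $\dim m(X^{\ot n})\le d(t)d(X)^n$ for $n\ge1$;\\
(ii) $\theta$ acts on $m$ by a scalar of absolute value $2$;\\
(iii) the eigenvalues of any $x\in\cA(Y,Y)$ on $m(Y)$ have absolute value at most $2^{\deg x}$.
\end{lemma}
\begin{proof}
Let $\widehat\cA(Y,Y')$ consist of the Laurent series $x=\sum_{j\ge j_0}x_j\hbar^j$ with $x_j\in\cA(Y,Y')$ and $\deg x_j-j\to-\infty$. It is complete for the submultiplicative norm $\|x\|=\max_j2^{\deg x_j-j}$. Let $\widehat{\mathfrak n}$ be the ideal of series with coefficients in $\mathfrak n$. An inverse of $1-\hbar\theta_t$ modulo $\widehat{\mathfrak n}$ would have $x_j\equiv\theta_t^j$ for $j\ge0$, contradicting Lemma \ref{primes}. So this central element kills some simple module over $\widehat\cA(t,t)/\widehat{\mathfrak n}$. Extend it to a simple module $\widehat m$ over the category $\widehat\cA/\widehat{\mathfrak n}$.

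Let $Y$ contain $t$. The image $Q_Y$ of $\widehat\cA(Y,Y)$ in $\End\widehat m(Y)$ is a primitive Banach algebra. By Lemma \ref{pi} it satisfies the multilinear identities of matrices of size $\lfloor d(t\ot Y)\rfloor$. By Kaplansky's theorem \cite{rowen} it is central simple, of degree at most $d(t\ot Y)$. Since $Q_t$ is a corner of $Q_Y$, all these algebras have the same center $K\subset Q_t$. As a commutative Banach ring, the field $K$ has an absolute value bounded by its norm \cite[Theorem 1.2.1]{berkovich}. This absolute value is trivial on $\mathbb C$, and $|\hbar|=1/2$. Extend it to the algebraic closure $\mathbb K$.

The reduced trace of $Q_Y$ has the form $x\mapsto\sum a_ixb_i$, so it is bounded. Thus the power sums of the eigenvalues of $x$ are $O(\|x\|^n)$, and these eigenvalues have absolute value at most $\|x\|$. Take for $m$ a simple $\cA\ot\mathbb K$-subquotient of $\widehat m\ot_K\mathbb K$ with $m(t)\ne0$. On it $\theta=\hbar^{-1}$.
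\end{proof}

\begin{proposition}\label{measure}
There is a valuation $w$ on $\cC$ with $w(t)>0$.
\end{proposition}
\begin{proof}
For a module $m'$ put $m'\cdot Z=m'(Z\triangleright-)$. By rigidity $m\cdot Z$ is finitely generated, so it has a finite dimensional endomorphism algebra. Let $\mathcal M$ be the set of isomorphism classes of indecomposable summands of all the $m\cdot Z$. Let $M_Z(m',m'')$ be the multiplicity of $m''$ in $m'\cdot Z$. These matrices have finite rows, and $M_{Z\ot Z'}=M_ZM_{Z'}$.

On each $m'\in\mathcal M$ the rotation has a single eigenvalue; write its absolute value as $2^{\ell(m')}$. Let $\partial$ be the derivation which multiplies the $(m',m'')$ entry of a matrix by $\ell(m'')-\ell(m')$. By the first relation in (\ref{lantern}) and Lemma \ref{module}(iii), this factor is bounded by $|Z|$ on the nonzero entries of $M_Z$. Take determinants in the second relation, on the multiplicity space of an indecomposable summand of $m'\cdot(Z\ot Z')$. The eigenvalues of $c^2$ are complex numbers, of absolute value $1$ in $\mathbb K$, so we obtain
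\begin{equation}\label{vafa}
[\partial M_Z,M_{Z'}]=0.
\end{equation}

Since $(m\cdot t)(\one)=m(t)$, some summand $m_1$ of $m\cdot t$ has $m_1(\one)\ne0$. As $\theta_\one=1$, we have $\ell(m_1)=0$, while $\ell(m)=1$. By adjunction, the simple module $m$ is a quotient of $m_1\cdot t^*$.

Put $u_n(m')=\dim m'(X^{\ot n})$. Then $M_Xu_n=u_{n+1}$ and $u_{n+1}(m_1)\ge u_n(m)$. Let $\lambda_0=\limsup u_n(m)^{1/n}$, which lies in $[1,\infty)$. Following Patterson \cite{patterson}, choose $g_n>0$ with $g_{n+1}/g_n\to1$ and $\sum g_n\lambda_0^{-n}u_n(m)=\infty$. Normalize $\sum g_nx^{-n}u_n$ at $m$ and take a limit point as $x\downarrow\lambda_0$. It belongs to the compact convex set
\[
\{h\ge0:\ M_Xh=\lambda_0h,\ h(m)=1\}
\]
and is positive at $m_1$. So some extreme point $h$ of this set is positive at $m_1$. By extremality, a function $h'$ with $M_Xh'=\lambda_0h'$ and $|h'|\le Ch$ is a multiple of $h$.

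We prove by induction on $k$ that $h$ is an eigenvector of every $\partial^kM_Z$. The function $(\partial^kM_Z)h$ is bounded by a multiple of $h$, so it is enough to see that $[\partial^kM_Z,M_X]h=0$. This is clear for $k=0$. For $k\ge1$, applying $\partial^{k-1}$ to (\ref{vafa}) expresses $[\partial^kM_Z,M_X]$ through commutators $[\partial^iM_Z,\partial^jM_X]$ with $i,j<k$, and these kill $h$.

Consequently, the finitely supported measure $\mu_Z$ on $\mathbb R$ which puts the masses $M_Z(m',m'')h(m'')/h(m')$ at the points $\ell(m'')-\ell(m')$ is the same for all $m'$ with $h(m')>0$. It follows that $\mu_{Y\oplus Z}=\mu_Y+\mu_Z$ and $\mu_{Y\ot Z}=\mu_Y*\mu_Z$. All supports lie in the finitely generated group spanned by the support of $\mu_X$, and $\mu_t$ has an atom at $-1$. Choose a homomorphism from this group to $\mathbb Z$ which is positive at $-1$, and let $w(Z)$ be its maximum on the support of $\mu_Z$.
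\end{proof}

\begin{theorem}\label{valuation}
If $\cC$ is admissible and $\cC_{ad}$ is infinite, then $\cC$ has a valuation which is positive on some simple object of $\cC_{ad}$.
\end{theorem}
\begin{proof}
Consider the pairs $(Y,\tau)$ with $Y\in\cC_{ad}$ and $\tau^2=\kappa_Y$, multiplied by $(Y,\tau)\ot(Z,\tau')=(Y\ot Z,c^2(\tau\ot\tau'))$. By (\ref{kappa}) they form a $\mathbb Z/2$-equivariantization of $\cC_{ad}$, which is admissible, infinite, and has a twist. Apply Proposition \ref{measure} to it. The valuation vanishes on the object $(\one,-1)$ of order two, so it descends to a valuation $w$ on $\cC_{ad}$.

Let $G$ be the group of fractions of the monoid of nonzero objects of $\cC$ which are homogeneous for the universal grading. Its elements of trivial degree are quotients of objects of $\cC_{ad}$, so $w$ defines a homomorphism from this subgroup to $\mathbb Z$. The quotient group is finitely generated. Hence a positive multiple of $w$ extends to a homomorphism $G\to\mathbb Z$. The maximum rule holds for two objects of the same degree, as one sees by tensoring with an object of the opposite degree. We extend to all objects by the maximum rule.
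\end{proof}

\section{Cartan products and triangular functors}

Fix a valuation $w$ on $\cC$. Let $Y[n]$ be the sum of the simple subobjects $a\subset Y$ with $w(a)=n$. The {\bf Cartan product}
\[
Y\star Z=\bigoplus_{m,n}(Y[m]\ot Z[n])[m+n]
\]
is a natural direct summand of $Y\ot Z$, nonzero when $Y$ and $Z$ are. With the restriction of $c$ it is a second braided monoidal structure on $\cC$, usually not rigid.

Apply Lemma \ref{cone} to this product and to the closed cone generated by the functions $\len(-\star A)$. We get an additive function $\delta$ with $\delta(Y\star Z)=\delta(Y)\delta(Z)$ and $1\le\delta(a)\le d(a)^2$ for simple $a$. Moreover,
\begin{equation}\label{delta}
\len(Y\star A)\ge\len(Z\star A)\text{ for all }A\quad\Longrightarrow\quad\delta(Y)\ge\delta(Z).
\end{equation}

\begin{definition} (cf. \cite{tambara})
A {\bf Tambara module} is a linear functor $\Phi:\cC\to\cC$ with natural maps $s_{Y,Z}:\Phi(Y)\star Z\to\Phi(Y\star Z)$, such that $s_{Y,\one}=1$ and $s_{Y,Z\star Z'}=s_{Y\star Z,Z'}(s_{Y,Z}\star1)$.
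\end{definition}

Tambara modules form an abelian category, and composition is a biexact monoidal product on it. One example is $T_A=A\star-$, with $T_AT_B=T_{A\star B}$. Another is $N_Y=Y\ot-$, with $s$ given by inclusion followed by projection. It is a finite direct sum of modules $N_{Y,\mu}$, where $N_{Y,\mu}(a)=(Y\ot a)[w(a)+\mu]$ for simple $a$. If $b$ is simple, the component of $N_b$ of highest degree is $N_{b,w(b)}=T_b$.

We define the {\bf rank} $r(\Phi)\in[0,\infty]$ by
\[
\rho_\Phi(Y)=\inf_{Z\ne0}\frac{\delta(\im s_{Y,Z})}{\delta(Z)},\qquad r(\Phi)=\sup_{Y\ne0}\frac{\rho_\Phi(Y)}{\delta(Y)} .
\]
Both are monotone limits along the nonzero objects, directed by $\star$-divisibility. So $\rho_\Phi$ is additive, and the supremum may be taken over simple $Y$. The maps $s_{A,-}$ form a morphism $\sigma_A:T_{\Phi(A)}\to\Phi T_A$, whose image we denote by $\Phi_A$. Directly from the definitions,
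\[
r(\Phi_A)=\rho_\Phi(A),\qquad r(T_A)=\delta(A),\qquad r(T_A\Phi)=r(\Phi T_A)=\delta(A)r(\Phi).
\]

\begin{lemma}\label{rank}
The rank is additive on exact sequences. It is zero if and only if for each $Y$ there is $Z\ne0$ with $s_{Y,Z}=0$.
\end{lemma}
\begin{proof}
Let $0\to\Phi'\to\Phi\to\Phi''\to0$ be exact. The maps $s$ are block triangular, so $r(\Phi)\ge r(\Phi')+r(\Phi'')$. On the other hand, $\im s_{Y,Z}$ is an extension of $\im s''_{Y,Z}$ by a subobject of $\Phi'(Y\star Z)$. Hence
\[
\delta(\im s_{Y,Z\star Z'})\le\delta(\im s''_{Y,Z})\,\delta(Z')+\delta(\im s'_{Y\star Z,Z'}),
\]
and the opposite inequality follows by taking limits in $Z'$, $Z$ and $Y$.

Suppose that $s_{Y,z}\ne0$ for all simple $z$. Then
\[
\len((\im s_{Y,Z})\star A)\ge\len(\im s_{Y,Z\star A})\ge\len(Z\star A),
\]
so $\rho_\Phi(Y)\ge1$ by (\ref{delta}). This proves the nontrivial half of the last statement.
\end{proof}

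By this description, the modules of rank zero form a Serre subcategory stable under composition on either side. The quotient $\cT$ is an abelian category with a biexact monoidal product. A nonzero submodule of the identity functor is supported on a set of simple objects stable under $\star$, so it has rank $1$ and its morphisms to the identity functor are scalars. Thus the unit of $\cT$ is simple with endomorphism algebra $\mathbb C$, and
\begin{equation}\label{homs}
\dim\Hom_\cT(\one,\Phi)\le r(\Phi).
\end{equation}

Define $\gamma_{A,\Phi}:T_A\Phi\to\Phi T_A$, at the object $Y$, as $\Phi(c_{A,Y}^{-1})\,s_{Y,A}\,c_{A,\Phi(Y)}$. It is a morphism of Tambara modules, by the hexagon axioms and the naturality of $s$. It is natural in $\Phi$, multiplicative in $A$ and in $\Phi$, and invertible for $\Phi=T_B$.

\begin{lemma}\label{finite}
(i) $\gamma_{A,\Phi}$ is a monomorphism in $\cT$, and an isomorphism if $r(\Phi)<\infty$.\\
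(ii) $r(\Phi\Psi)=r(\Phi)r(\Psi)$ if both ranks are finite.\\
(iii) $r(N_Y)\le d(Y)$.
\end{lemma}
\begin{proof}
(i) By naturality applied to $\sigma_B$, the image of $\gamma_{A,\Phi T_B}$ contains $\Phi_BT_A$. This morphism is $\gamma_{A,\Phi}T_B$ followed by an isomorphism. Hence the image of $\gamma_{A,\Phi}$ has rank at least $\delta(A)\rho_\Phi(B)/\delta(B)$ for all $B$, which settles the case of finite rank. In general, let $\Psi$ be the kernel of $\gamma_{A,\Phi}$. Then $\Psi_B$ lies in the kernel of $\gamma_{A,\Phi_B}$, and $\Phi_B$ has finite rank. So $\rho_\Psi(B)=0$ for all $B$.

(ii) With $W=\im s^\Psi_{Y,Z}$ we have $\rho_{\Phi\Psi}(Y)\le\rho_\Phi(W)/\delta(Z)$. Therefore $r(\Phi\Psi)\le r(\Phi)r(\Psi)$. Equality holds for $\Phi=T_B$, and so, by additivity, for all quotients of $T_B$. In general, (i) gives
\[
\delta(A)r(\Phi\Psi)=r(\Phi T_A\Psi)\ge r(\Phi_A\Psi)=\rho_\Phi(A)r(\Psi).
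\]

(iii) Let $\Phi=N_Y$ and let $a$ be simple. By (i), $(\Phi_a)^n$ embeds in $\Phi^nT_a^n$ in $\cT$. Being a quotient of $T_{\Phi(a)}^n$, its image is generated by its value at $\one$. So (ii) gives $\rho_\Phi(a)^n\le\delta(Y^{\ot n}\ot a^{\star n})$. By Theorem \ref{growth}, the functions $\len$, $d$ and $\delta$ agree up to factors $e^{o(n)}$ on the objects involved. The right side is thus at most $e^{o(n)}d(Y)^n\delta(a)^n$.
\end{proof}

For $f:A\to Y\ot a$ in $\cC$, we call $\widehat f=\sigma_aT_f:T_A\to N_YT_a$ the {\bf leading coefficient} of $f$. For simple $a$, let $\iota_a:T_a\to N_a$ and $\pi_a:N_a\to T_a$ be the inclusion and the projection.

\begin{proposition}\label{tensor}
There are graded isomorphisms $N_YN_Z\cong N_{Y\ot Z}$ in $\cT$ which make $N$ a monoidal functor. Under them, $N_{c_{Y,Z}}$ maps $N_{Y,\mu}N_{Z,\nu}$ into $\bigoplus_{k\ge0}N_{Z,\nu+k}N_{Y,\mu-k}$, and its component with $k=0$ is invertible. For simple $a,b$ and $f:b\to Y\ot a$ we have $\widehat f=(1\ot\pi_a)N_f\iota_b$.
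\end{proposition}
\begin{proof}
Fix a total degree $\tau$. As a functor, $N_{Y\ot Z,\tau}=\bigoplus_\nu N_{Y,\tau-\nu}N_{Z,\nu}$. Let $G_\nu$ be the sum of the terms of index at most $\nu$. The summands of $y\ot z$ outside $y\star z$ have smaller valuation. Hence $G_\nu$ is a submodule, and $G_\nu/G_{\nu-1}=N_{Y,\tau-\nu}N_{Z,\nu}$ as Tambara modules. Let $G'_\mu$ be the inverse image under $c_{Y,Z}$ of the analogous filtration of $N_{Z\ot Y,\tau}$. For $\mu+\nu=\tau$ put $I_{\mu,\nu}=G'_\mu\cap G_\nu$.

Given $f:A\to Y\ot a$ and $g:B\to Z\ot b$, define
\begin{gather*}
f\bullet g:\ A\star B\subset A\ot B\xrightarrow{(1\ot c_{a,Z}\ot1)(f\ot g)}Y\ot Z\ot a\ot b\to Y\ot Z\ot(a\star b),\\
\widehat f\bullet\widehat g=(N_Y\gamma_{a,N_Z}T_b)\circ(\widehat f\,\widehat g):\ T_{A\star B}\to N_YN_ZT_{a\star b}.
\end{gather*}
Suppose that $a,b$ are simple and that $f,g$ take values in $N_{Y,\mu}(a)$ and $N_{Z,\nu}(b)$. At a simple object $z$, the morphism $\widehat{f\bullet g}$ factors through $Y\ot(a\ot N_{Z,\nu}(b\star z))$, by a map which is the identity on $Y$. The bracket has valuation at most $w(a)+w(b)+w(z)+\nu$, with equality only on $a\star N_{Z,\nu}(b\star z)$. So $\widehat{f\bullet g}$ takes values in $G_\nu T_{a\star b}$, and modulo $G_{\nu-1}$ it is $\widehat f\bullet\widehat g$. After composition with $c_{Y,Z}$ it factors through $Z\ot(A\ot b\ot z)$, by the naturality of $c_{-,Z}$. So it also takes values in $G'_\mu T_{a\star b}$.

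Take for $f$ and $g$ the inclusions of $N_{Y,\mu}(a)$ and $N_{Z,\nu}(b)$. By Lemma \ref{finite}, the image of $\widehat f\bullet\widehat g$ has rank $\rho_{N_{Y,\mu}}(a)\rho_{N_{Z,\nu}}(b)$. Dividing by $\delta(a)\delta(b)$ and taking the supremum, we see that $I_{\mu,\nu}\to G_\nu/G_{\nu-1}$ is onto in $\cT$. Therefore the $I_{\mu,\nu}$ span $N_{Y\ot Z,\tau}$, and $G_{\nu-1}+G'_{\tau-\nu}$ is the whole object, for each $\nu$. By Lemma \ref{finite}(ii) the ranks of these two terms add up to the total rank, so the sum is direct. Thus $I_{\mu,\nu}$ maps isomorphically onto $G_\nu/G_{\nu-1}$ and onto $G'_\mu/G'_{\mu-1}$.

The inverses of the first of these maps define a natural isomorphism $J:N_YN_Z\to N_{Y\ot Z}$, for which the statement about $c_{Y,Z}$ is now clear. By construction $J\circ(\widehat f\bullet\widehat g)=\widehat{f\bullet g}$. Both products $\bullet$ are associative. So the two maps $N_YN_ZN_W\to N_{Y\ot Z\ot W}$ agree on the image of every triple product of leading coefficients. The relative rank of such an image can be made arbitrarily close to $1$, so the two maps are equal. Finally, $(1\ot\pi_a)J^{-1}$ is the projection of $N_{Y\ot a}$ onto the last quotient of the filtration $G$, which gives the formula for $\widehat f$.
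\end{proof}

\begin{definition}\label{triangular}
A {\bf triangular functor} is a tensor functor $F:\cC\to\cD$, with $\cD$ admissible and graded by $\mathbb Z$ (we call this degree the {\bf height}), such that:\\
(a) every object of $\cD$ is a summand of some $F(Y)$, and $d(F(Y))=d(Y)$;\\
(b) $F(c)=c+\sum_{k>0}R_k$, where $R_k:F(Y)\ot F(Z)\to F(Z)\ot F(Y)$ lowers the height in $F(Y)$ by $k$;\\
(c) for each proper subobject $W\subset F(Y)$, there are simple $a,b$ and $f:b\to Y\ot a$ such that $\widehat f=(1\ot\pi_a)F(f)\iota_b$ does not factor through $W\ot T_a$.\\
Here $T_a$ is the component of $F(a)$ of greatest height, with inclusion $\iota_a$ and projection $\pi_a$.
\end{definition}

\begin{proposition}\label{levi}
There is a triangular functor $F_w$ for which $T_a$ has height $w(a)$.
\end{proposition}
\begin{proof}
Let $\cD$ be the smallest linear monoidal subcategory of $\cT$, closed under sums and summands, which contains the $N_f$, the isomorphisms $J^{\pm1}$ and the projections onto the $N_{Y,\mu}$. It is rigid and graded by $\mu$. Let $F_w=N$.

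By triangularity, the components $k=0$ of $N_c$ satisfy the hexagon axioms. They are natural for the $N_f$ and for the projections, hence also for products of these. So they define a braiding on $\cD$, and (b) holds. By (\ref{homs}), $\cD$ has finite dimensional morphism spaces and moderate growth. By \cite[Corollary 1.7]{ep}, its quotient by the tensor ideal of negligible morphisms is semisimple. We show that $\cD$ has no nonzero proper tensor ideal.

A nonzero ideal contains a nonzero $u:N_Y\to\one$, whose kernel in $\cT$ has rank $r(N_Y)-1$. So, for a suitable simple $a$, the morphism $(uT_a)\sigma_a:T_{Y\ot a}\to T_a$ is nonzero. It belongs to the ideal, since $\sigma_a$ is a sum of leading coefficients. As $T_a$ has no nonzero submodule of rank zero, it is represented by a nonzero morphism $\Psi\to T_a$, with $\Psi\subset T_{Y\ot a}$. Choose simple objects $z$ and $y\subset\Psi(z)$ such that $y\to a\star z$ is nonzero. Then the identity of $T_y$ factors in $\cD$ as
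\[
T_y\to T_{Y\ot a}T_z\to T_aT_z\to T_y ,
\]
so it is in the ideal. Lemma \ref{summand}, applied to a power of $X$ containing $y$, shows that the identity of $\one$ is in the ideal too.

Thus $\cD$ is admissible. Since $[X^{\ot n}:\one]\le[N_X^n:\one]\le r(N_X)^n\le d(X)^n$, the uniqueness in Theorem \ref{growth} shows that $r$ is the function $d$ of $\cD$ and that $r(N_Y)=d(Y)$. This gives (a). Property (c) holds because the relative rank of the image of $\sigma_a$ can be made arbitrarily close to $1$.
\end{proof}

\begin{theorem}\label{torus}
There is a triangular functor $F:\cC\to\cD$ with $\cD_{ad}$ finite.
\end{theorem}
\begin{proof}
By a {\em character} we mean here a ring homomorphism $\ch:\Gr(\cC)\to\mathbb R[x^{\pm1}]$ which specializes to $d$ at $x=1$, and such that the nonzero coefficients of each $\ch Y$ are at least $1$. Its degree $w$ is a valuation. For $x\ge1$ we have $x^{w(a)}\le\ch a\le d(a)x^{w(a)}$, so by Theorem \ref{growth}
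\[
\ch Y=\lim_n\Bigl(\sum_a[Y^{\ot n}:a]\,x^{w(a)}\Bigr)^{1/n}.
\]
A character is therefore determined by its valuation, and it equals the graded dimension of $F_w$.

Choose a character for which the total number of monomials in the $\ch a$, for $a\subset X$ simple, is maximal; this number is at most $d(X)$. Let $F:\cC\to\cD$ be the corresponding functor. Suppose that $\cD_{ad}$ is infinite. By Theorem \ref{valuation} and Proposition \ref{levi}, there is a triangular functor $F'$ on $\cD$ which does not send $\cD_{ad}$ into height zero. Then $F'(y)$ is not homogeneous for some simple $y\subset F(X)$. For large $k$, the character
\[
Y\mapsto\sum_{\mu,\nu}d\bigl(F'(F(Y)_\mu)_\nu\bigr)\,x^{k\mu+\nu}
\]
has more monomials, a contradiction.
\end{proof}

\section{Triangular functors and quantum groups}

Let $F:\cC\to\cD$ be as in Theorem \ref{torus}, and let $\Lambda,\beta$ be given by Lemma \ref{lattice}. The height factors through the $\Lambda$-degree. We write $Y$ for $F(Y)$, $R$ for the image of the braiding of $\cC$, and $c$ for the braiding of $\cD$.

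\begin{definition}
A {\bf Chevalley system} consists of an object $V\in\cD$ whose summands have positive height, and of morphisms $e_Y:V\ot Y\to Y$ and $f_Y:Y\to V\ot Y$, natural in $Y\in\cC$, such that
\begin{align}
e_{Y\ot Z}&=e_Y\ot1+(1\ot e_Z)(c_{V,Y}\ot1),\label{le}\\
f_{Y\ot Z}&=f_Y\ot1+(c_{Y,V}\ot1)(1\ot f_Z),\label{lf}\\
f_Ye_Y&=(1\ot e_Y)(c_{V,V}\ot1)(1\ot f_Y)+1-c^2_{V,Y}.\label{ef}
\end{align}
If $V$ is simple of degree $\alpha$, the system is {\bf generic} if $e\ne0$ and $\beta(\alpha,\Lambda)$ does not consist of roots of unity.
\end{definition}

The component of a Chevalley system along a direct summand of $V$ is again a Chevalley system.

\begin{lemma}\label{rankone}
In a generic system, $V$ is invertible and $c_{V,V}$ is a scalar $q_V$ of infinite order. There is a homomorphism $\alpha^\vee:\Lambda\to\mathbb Z$ with $c^2_{V,y}=q_V^{\alpha^\vee(\deg y)}$ for all simple $y\in\cD$. If $y\subset F(Y)$ is killed by $f$, then $\alpha^\vee(\deg y)\le0$. The set of degrees of $F(Y)$ is stable under $\mu\mapsto\mu-\alpha^\vee(\mu)\alpha$.
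\end{lemma}
\begin{proof}
Let $\cY$ be the category of subquotients of the triples $(F(Y),e,f)$, with the morphisms of $\cD$ commuting with $e$ and $f$. It is a tensor category by (\ref{le}) and (\ref{lf}). Let $M\in\cY$, and let $y\subset M$ be simple in $\cD$ and killed by $f$. Applying $e$ and then $f$, each $m$ times, gives an endomorphism $\Sigma_m$ of $V^{\ot m}\ot y$. It vanishes for large $m$, by height.

We factor $\Sigma_m$ as in \cite{hs}. Let $c_i$ be the braiding of the factors $i$ and $i+1$, and put
\[
A=\sum_{j=1}^mc_1\cdots c_{j-1},\qquad A'=\sum_{j=1}^mc_{m-1}\cdots c_j,\qquad\tau_m=c_1\cdots c_{m-1}c_m^2 .
\]
Relation (\ref{ef}) gives $\Sigma_m=(1\ot\Sigma_{m-1})(A-\tau_mA')$. The quantum symmetrizer satisfies $S_m=(1\ot S_{m-1})A=(S_{m-1}\ot1)A'$, and $(1\ot S_{m-1})\tau_m=\tau_m(S_{m-1}\ot1)$. By induction,
\begin{equation}\label{shap}
\Sigma_m=(1-\tau_1)(1-\tau_2)\cdots(1-\tau_m)S_m,
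\end{equation}
where $\tau_j$ acts on the last $j+1$ factors. Put $q=\beta(\alpha,\alpha)$ and $k=\beta(\alpha,\deg y)^2$. Since $\tau_j^j$ is the full twist, (\ref{eigen}) shows that $1-\tau_j$ is invertible unless $q^{j-1}k$ is a root of unity. If $M$ is simple in $\cY$ and $y$ has least height, then $y$ generates $M$ and no subobject of greater height is killed by $f$. In that case
\begin{equation}\label{simple}
M=\bigoplus_m(V^{\ot m}\ot y)/\ker\Sigma_m .
\end{equation}

Suppose first that $q$ is a root of unity. Call $M$ {\em typical} if $\beta(\alpha,\mu)$ has infinite order for all its degrees $\mu$. If $M$ is simple and typical, then $M=\mathcal B\ot y$ by (\ref{shap}) and (\ref{simple}), where $\mathcal B=\bigoplus V^{\ot m}/\ker S_m$ is the Nichols algebra of $V$. So $M$, and therefore $M\ot M^*$, is a free module over the Hopf algebra $\mathcal B$. The trivial module is not a summand of a free one, as $\mathcal B\ne\one$ is graded and connected. Hence every morphism $M\to M^{**}$ of $\cY$ has trace zero. Traces are additive along the socle filtration \cite[\S4.7]{egno}, so this holds for all typical $M$. Any composite $\one\to M\ot B\to\one$ is such a trace, and thus vanishes.

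Now $F(X)=M\oplus M'$ in $\cY$, where $M$ is typical and $\beta(\alpha,-)$ is torsion on the degrees of $M'$. We have $M\ne0$ because the system is generic. All the objects $M'^{\ot j}\ot M$ are typical, which contradicts Lemma \ref{summand}.

So $q$ has infinite order. Then every $S_m$ is invertible. Indeed, the first nonzero kernel would be primitive in the tensor algebra of $V$. It would be fixed by the square of the antipode, which is the full twist, contrary to (\ref{eigen}). At most one factor $1-\tau_j$ is singular, and $\Sigma_m=0$ for large $m$. Hence $\tau_{n+1}=1$ for a unique $n\ge0$, and (\ref{simple}) reads $M=\bigoplus_{m\le n}V^{\ot m}\ot y$.

If $n=0$ for all simple $M$, then $\beta(\alpha,-)$ is torsion on all degrees, which is false. So $n\ge1$ occurs. The equation $\tau_{n+1}=1$ then has the form $c_{V,V}\ot1_W=1_V\ot g$, and a nonzero partial trace over $W$ shows that $c_{V,V}$ is a scalar $q_V$. Its mate $V^*\ot V\to V\ot V^*$ is invertible and factors through $\one$, so $V$ is invertible. The equation $\tau_{n+1}=1$ now says $c^2_{V,y}=q_V^{-n}$, and $c^2_{V,V^{\ot m}\ot y}=q_V^{2m-n}$. All the remaining statements follow.
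\end{proof}

For $g:V\ot Z\to Z'$ and $k:Y\to V\ot Y'$ we write
\[
g*k=(g\ot1)(1\ot c_{Y',Z})(k\ot1):\ Y\ot Z\to Z'\ot Y'.
\]

\begin{proposition}\label{quantum}
Let $(V,e,f)$ be a Chevalley system with $V=V_1\oplus\dots\oplus V_l$, whose components $(V_i,e_i,f_i)$ are generic. Then $l\le\operatorname{rank}\Lambda$. Moreover, $F$ lifts to a tensor functor to a standard category, whose braiding is given on $F(\cC)$ by morphisms $R^U$ commuting with $e$ and $f$. The difference $R^U-c$ is a linear combination of terms $e_I*f_J$, where $e_I$ and $f_J$ are nonempty monomials in the $e_i$ and the $f_i$.
\end{proposition}
\begin{proof}
Let $\alpha_i,\alpha_i^\vee,q_i$ be given by Lemma \ref{rankone}, and put $a_{ij}=\alpha_i^\vee(\alpha_j)$. Then $a_{ii}=2$ and $q_i^{a_{ij}}=q_j^{a_{ji}}$. For $i\ne j$, the mate $V_j\to X\ot X^*$ of $e_j$ is nonzero, and it is killed by $f_i$ by (\ref{lf}) and (\ref{ef}). So $a_{ij}\le0$, and $(a_{ij})$ is a generalized Cartan matrix.

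Each $\alpha_j$ is a difference of two degrees of $F(X)$, and so is each of its images under the Weyl group. The real roots thus have bounded height, so there are finitely many, and the matrix is of finite type \cite[Proposition 4.9]{kac}. In particular the $\alpha_i$ are linearly independent.

On each connected component of the Dynkin diagram, $q_i=q^{(\alpha_i,\alpha_i)}$ for some $q$ of infinite order. Let $U$ be the tensor product of the corresponding quantum groups, $P$ its weight lattice, and $\beta_0$ the product of the bicharacters $q^{(\lambda,\mu)}$. The $\alpha_i^\vee$ grade $\cD$ by $P$. When the braiding is divided by $\beta_0$, the $V_i$ become transparent with trivial self-braiding. So (\ref{split}) embeds $\cD$ in $\Vect_P^{\beta_0}\boxtimes\,\overline\cD$, sending $V_i$ to $\alpha_i\boxtimes\one$.

The $e_i$ and $f_i$ are now operators on $P$-graded multiplicity spaces. With $K_i=\beta_0(\alpha_i,-)$, relations (\ref{le})--(\ref{ef}) become
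\begin{gather*}
\Delta e_i=e_i\ot1+K_i\ot e_i,\qquad\Delta f_i=f_i\ot1+K_i\ot f_i,\\
[e_j,K_i^{-1}f_i]=\delta_{ij}(K_i-K_i^{-1}).
\end{gather*}
The Serre relations follow in the usual way. Under the adjoint action of the $i$-th copy of $U_q(\mathfrak{sl}_2)$, the operator $e_j$ is a lowest weight vector of weight $a_{ij}$ in a finite dimensional module. So $(\operatorname{ad}e_i)^{1-a_{ij}}e_j=0$, and similarly for the $f_j$. Thus $F$ lifts to $\Rep U\boxtimes\overline\cD$, whose braiding has the stated form. Since $\overline\cD_{ad}$ is finite, Lemma \ref{lattice} embeds this category in a standard one.
\end{proof}

\begin{lemma}\label{extend}
In the situation of Proposition \ref{quantum}, suppose that $R\ne R^U$. Let $n$ be the least integer with $R'_n:=R_n-R_n^U\ne0$. Then there is a Chevalley system $(V\oplus V',e\oplus e',f\oplus f')$ such that $V'\ne0$ has height $n$, $R'_n=e'*f'$, and $e',f'$ are nonzero on every simple summand of $V'$.
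\end{lemma}
\begin{proof}
By rigidity, morphisms $Y\ot Z\to Z\ot Y$ correspond to morphisms $Y\ot{}^*Y\to Z\ot Z^*$, in such a way that $g*k$ corresponds to the composite of the mates of $k$ and $g$. So $R'_n$ amounts to a morphism of ind-objects $\bigoplus_aa\ot{}^*a\to\prod_bb\ot b^*$, where $a,b$ run over the simple objects of $\cC$. Let $V'$ be its image. We obtain natural $e',f'$ with $R'_n=e'*f'$. They can be cancelled: if $e'_Z*k=0$ for all $Z$ then $k=0$, and if $g*f'_Y=0$ for all $Y$ then $g=0$.

Subtracting the hexagon axioms for $R$ and $R^U$ gives
\begin{align*}
R'_n(Y,Z\ot W)&=(1\ot c)(R'_n\ot1)+(1\ot R'_n)(c\ot1),\\
R'_n(Y\ot Z,W)&=(R'_n\ot1)(1\ot c)+(c\ot1)(1\ot R'_n).
\end{align*}
After cancellation these are (\ref{le}) for $e'$ and (\ref{lf}) for $f'$. The latter shows that $V'$ is a quotient of $X\ot{}^*X$, so $V'\in\cD$.

Both $R$ and $R^U$ commute with $e_{Y\ot Z}$. Subtract, keep the part which raises the height in $Z$ by $n$, and cancel $e'_Z$. Do the same with $f_{Y\ot Z}$, keeping the part which lowers the height in $Y$ by $n$. We obtain
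\begin{equation}\label{mixed}
f'e=(1\ot e)(c_{V,V'}\ot1)(1\ot f'),\qquad fe'=(1\ot e')(c_{V',V}\ot1)(1\ot f).
\end{equation}
By naturality, $R$ also commutes with $e'_{Y\ot Z}$. The part of this identity which raises the height in $Z$ by $n$ is
\[
R_n(e'_Y\ot1)+e'_Z*c^2_{V',Y}=e'_Z*1+(1\ot e'_Y)(c_{V',Z}\ot1)(1\ot R_n).
\]
Write $R_n=R_n^U+e'*f'$. The terms involving $R_n^U$ cancel by the second relation in (\ref{mixed}). Cancelling $e'_Z$ leaves (\ref{ef}) for $e',f'$. Together with (\ref{mixed}), this is (\ref{ef}) for $V\oplus V'$.
\end{proof}

\begin{lemma}\label{generic}
In Lemma \ref{extend}, some simple summand of $V'$ gives a generic system.
\end{lemma}
\begin{proof}
Let $(W,e'',f'')$ be the component along any simple summand of $V'$. We first show that $\pi_ae''_a\ne0$ for some simple $a$. Otherwise $(1\ot\pi_a)e''_{Y\ot a}=e''_Y\ot\pi_a$. Since $e''$ kills $T_b$, the morphism $e''_Y\ot1$ kills all leading coefficients, and $e''_Y=0$ by Definition \ref{triangular}(c).

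Likewise $f''_a\iota_a\ne0$ for some simple $a$. Otherwise the image of $f''_Y\ot1$ is killed by all the maps $\pi_bF(g)(1\ot\iota_a)$, with $g:Y\ot a\to b$. These are the mates of the leading coefficients for the dual of $Y$, so (c) gives $f''_Y=0$.

Assume now that no summand is generic. Call $y\in\cD$ {\em special} if it is invertible and $c^2_{V',y}=1$. By Lemma \ref{lattice}, every simple object of $\cD$ has a tensor power containing a special object. For $A\in\cC$ let $A^{top}$ be the component of $F(A)$ of greatest height. Taking a tensor power of a suitable $a$ and using (\ref{le}), we find $A$ and a special summand $y\subset A^{top}$ onto which $e'$ has a nonzero projection.

In the same way, for each $W$ we find an object and a special summand of its top component on which $f''$ is nonzero. By (\ref{lf}), a tensor product of finitely many of these gives $A'$ and a special $y'\subset A'^{top}$ for which the mate $V'^*\ot y'\to F(A')$ of $f'$ is injective. Let $S$ be its image. By (\ref{ef}), $S$ is killed by $e$ and $e'$.

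Let $H$ be the largest subobject of $F(A)$ which lies $n$ below the top in height and is killed by $e$. By complete reducibility over $U$, the images of the $f_i$ form a complement to $H$ in this height. They are killed by $e'$, by (\ref{mixed}). So there is a simple $x\subset H$ on which the projection $V'\ot x\to y$ of $e'$ is nonzero.

We have $R=c+e'*f'$ on $y'\ot H$, and the second term takes values in $A^{top}\ot S$. We have $R=c$ on $H\ot y'$, on $A^{top}\ot S$ and on $S\ot A^{top}$. Therefore the double braiding of $\cC$ on $A'\ot A$ induces, on the subquotient $(y'\ot x)\oplus(S\ot y)$, the matrix
\[
\begin{pmatrix}c^2_{y',x}&0\\ c\circ(e'*f')&c^2_{S,y}\end{pmatrix}.
\]
Since $y$ and $y'$ are special, both diagonal entries equal the scalar $c^2_{y',y}$. The off-diagonal entry is, up to isomorphisms, a mate of $V'\ot x\to y$, so it is nonzero. This contradicts the diagonalizability of double braidings in $\cC$.
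\end{proof}

\begin{theorem}\label{main}
Every finitely generated semisimple braided tensor category of moderate growth over $\mathbb C$ has a braided tensor functor to a standard category.
\end{theorem}
\begin{proof}
Choose a Chevalley system as in Proposition \ref{quantum} with $l$ maximal; the case $l=0$, $R^U=c$, is allowed. If $R\ne R^U$, Lemmas \ref{extend} and \ref{generic} enlarge it. So $R=R^U$, that is, the lift of $F$ is braided.
\end{proof}

\section{A characterization of pseudosymmetric categories}

In this section $G$ denotes a functor as in Theorem \ref{main}. We begin with its fullness.

\begin{corollary}
If $a$ is simple and $\Hom(\one,G(a))\ne0$, then $a$ is transparent. Hence an admissible category whose symmetric center is that of vector spaces or of super vector spaces is a full braided subcategory of a standard category.
\end{corollary}
\begin{proof}
The mate $a\to a\ot Y\ot Y^*$ of $c^2_{a,Y}-1$ is zero or injective. Its image under the braided functor $G$ kills $\one\subset G(a)$, so it is zero. For the second statement, note that the odd line cannot be sent to $\one$.
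\end{proof}

According to \cite{psvo}, a braiding is {\bf pseudosymmetric} if and only if $c^2_{Y,Z}\ot1$ and $1\ot c^2_{Z,W}$ always commute. By \cite{ps}, all pure braids then act by commuting morphisms. By naturality, the property passes to the summands of the objects $G(Y)$. A semisimple tensor category is {\bf pointed} if its simple objects are invertible.

\begin{lemma}\label{fusion}
A pseudosymmetric braided fusion category has a braided tensor functor to a pointed braided fusion category.
\end{lemma}
\begin{proof}
After de-equivariantization, we may assume that the symmetric center is that of vector spaces or of super vector spaces \cite{dgno}. Let $a$ be simple. The odd line fixes no simple object \cite[Proposition 2.6]{eno2}, so the transparent part of $a\ot a^*$ is $\one$. The projection of an object $Y$ onto its transparent part is a polynomial in the partial traces over $Z$ of the $c^2_{Y,Z}$ \cite[\S3.1]{dgno}.

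Let $p_1,p_2\in\End(a\ot a^*\ot a)$ project the first two, respectively the last two, factors onto $\one$. They are built from partial traces of commuting pure braids, so they commute. By rigidity, $p_1p_2p_1$ and $p_2p_1p_2$ are nonzero multiples of $p_1$ and $p_2$. Hence $p_1=p_2$. A nonzero partial trace over the last factor shows that the projection of $a\ot a^*$ onto $\one$ is a scalar, so $a$ is invertible.
\end{proof}

We may shrink the fusion factor $\cE$ so that each of its simple objects $x$ occurs in a simple summand $L\boxtimes\mu\boxtimes x$ of some $G(Y)$. We assume this in what follows.

\begin{corollary}
Let $\cC$ be admissible, and suppose that the eigenvalues of its double braidings generate a torsion-free subgroup of $\mathbb C^*$. Then $\cC$ has a braided tensor functor to a standard category in which $\cE$ is pointed.
\end{corollary}
\begin{proof}
For simple $x,x'\in\cE$, the quotient of two eigenvalues of $c^2_{x,x'}$ is a root of unity which lies in this subgroup. So $c^2_{x,x'}$ is a scalar, $\cE$ is pseudosymmetric, and Lemma \ref{fusion} applies.
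\end{proof}

\begin{theorem}
An admissible category is pseudosymmetric if and only if it has a braided tensor functor to a pointed braided category.
\end{theorem}
\begin{proof}
Pointed categories are pseudosymmetric and tensor functors are faithful, which proves one implication. Conversely, let $\cC$ be pseudosymmetric, and let $L\boxtimes\mu\boxtimes x$ be a simple summand of some $G(Y)$. Then $c^2\ot1$ and $1\ot c^2$ commute up to a scalar on $L^{\ot3}$.

Suppose that the highest weight $\lambda$ of $L$ has $\alpha_i^\vee(\lambda)>0$. The highest weight vectors of weight $3\lambda-\alpha_i$ in $L^{\ot3}$ form a plane. On it each of our operators has two eigenvalues whose quotient has infinite order. So they commute there, and have the same eigenlines. Let $v\in L$ and $v'\in L\ot L$ be highest weight vectors of weights $\lambda$ and $2\lambda-\alpha_i$. Then $v'\ot v$ is an eigenvector of the first operator. It is not an eigenvector of the second, because $f_iv\ot v$ does not lie in the submodule generated by $v\ot v$. This contradiction shows that $L$ is trivial.

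Thus $G$ takes values in $\Vect_\Lambda^\beta\boxtimes\,\cE$, and $\cE$ is pseudosymmetric. We conclude by Lemma \ref{fusion}.
\end{proof}

\end{document}
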